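\documentclass[12pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{times,amsfonts,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{condition}[theorem]{Condition}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\db}{\overline{\partial}}

\title{Lagrangian branched covers and the Hubbard--Masur theorem in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
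\subjclass[2020]{Primary 53D12; Secondary 14H70, 32Q65.}

\begin{document}

\begin{abstract}
Let $C$ be a closed Riemann surface of genus at least two, and let $L\subset T^*C$ be a real Lagrangian which is a branched cover of $C$, of any degree. We prove that if the periods of $L$ avoid a set of measure zero, then $L$ is Hamiltonian isotopic to exactly one smooth holomorphic spectral curve. This is a higher rank analog of the Hubbard--Masur theorem. It implies that all Lagrangian branched covers of a given degree are Lagrangian isotopic, and that the Hitchin bases of different complex structures on $C$ are canonically identified on open sets of full measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a closed Riemann surface of genus $g\geq 2$ with canonical bundle $K_C$, and let $N\geq 1$. Each point $\phi=(\phi_1,\dots,\phi_N)$ of the {\em Hitchin base} $\mathcal{B}_N(C)=\bigoplus_{i=1}^N H^0(K_C^{\otimes i})$ has a {\em spectral curve}
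\[
\Sigma_\phi=\{p^N+\phi_1p^{N-1}+\dots+\phi_N=0\}\subset T^*_{\op{hol}}C.
\]
If $\Sigma_\phi$ is smooth, it is a Lagrangian in the real cotangent bundle $(T^*C,\omega=d\lambda)$, where $\lambda=-\op{Re}(p\,dz)$.

The spectral networks of Gaiotto, Moore, and Neitzke \cite{GMN} turn rank one local systems on a spectral curve into rank $N$ local systems on $C$. Nho \cite{Nho} and Casals--Nho \cite{CN} interpreted this nonabelianization map in Floer theory. Ekholm--Longhi--Park--Shende \cite{ELPS} and Honda--Tian--Yuan \cite{HTY} quantized it by counting holomorphic curves of higher genus. These constructions start by forgetting the complex structure of the spectral curve and keeping only the real Lagrangian. In \cite{CN} the real Lagrangian is the primary object, and it need not be holomorphic at all.

This paper is about the passage in the opposite direction. We ask which real Lagrangians are spectral curves up to Hamiltonian isotopy, and how much of a spectral curve its Hamiltonian isotopy class remembers. We consider the following closed counterpart of the Betti Lagrangians of \cite{CN}.

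\begin{definition}\label{def: cover}
A closed embedded Lagrangian $L\subset T^*C$ is a {\em Lagrangian branched cover} if the projection $\pi:L\to C$ has finitely many critical points, and around each critical value there is a smooth orientation-preserving coordinate $z$ with the following property. Near each critical point over that value, $L$ is obtained from a curve which is holomorphic in the induced coordinates $(z,p)$ by adding the differential of a smooth function on the base.
\end{definition}

The basic local model is the two-valued graph of $d(\varphi\pm\op{Re}z^{3/2})$, where $\varphi$ is smooth. The definition does not involve the complex structure of $C$, and it includes all smooth spectral curves for all complex structures. A Lagrangian branched cover is connected (Lemma~\ref{lemma: adapted}), and $\pi$ orients it.

The {\em period class} of $L$ is $\per_L=[\lambda|_L]\in H^1(L;\R)$, which we also view as a linear map $H_1(L;\Q)\to\R$. It is invariant under Hamiltonian isotopy. We impose two conditions on it.

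\begin{condition}\label{cond: nonresonant}
$L$ is {\em nonresonant}, i.e., $\per_L:H_1(L;\Q)\to \R$ is injective.
\end{condition}

\begin{condition}\label{cond: null}
If $\gamma_1,\dots,\gamma_n\in H_1(L;\Q)$ are linearly independent, then the vector $(\per_L(\gamma_1),\dots,\per_L(\gamma_n))$ does not lie in $B_n$.
\end{condition}

Here $B_n\subset\R^n$ is the set of period vectors of holomorphic curves in $T^*_{\op{hol}}C$ with a cusp or a tangency. It is defined, and shown to have measure zero, in Section~\ref{subsection: integrable}. We call $L$ {\em generic} if both conditions hold. They exclude a subset of measure zero of $H^1(L;\R)$.

\begin{remark}
In \cite{HTY} the spectral curve has poles and is required to be real exact, i.e., $\per_L=0$. This is impossible for $N>1$ in the absence of poles, since $\lambda$ restricts to a harmonic form. Nonresonance is the opposite extreme.
\end{remark}

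The main theorem is the following.

\begin{theorem}\label{thm: main}
Let $L\subset T^*C$ be a Lagrangian branched cover of degree $N$.
\begin{enumerate}
\item If $L$ is generic, then it is Hamiltonian isotopic to a smooth spectral curve.
\item In all cases, $L$ is Lagrangian isotopic to a smooth spectral curve by an isotopy which changes $\per_L$ arbitrarily little. Any two Lagrangian branched covers of degree $N$ are Lagrangian isotopic.
\end{enumerate}
\end{theorem}

The proof uses no Floer theory. Floer theory enters only through the uniqueness argument of Thomas and Yau \cite{TY}, which upgrades (1) to a classification.

\begin{theorem}\label{thm: HM}
The generic smooth spectral curves form a subset of full measure of $\mathcal{B}_N(C)$. The map $\phi\mapsto\Sigma_\phi$ is a bijection from this subset to the set of Hamiltonian isotopy classes of generic Lagrangian branched covers of degree $N$.
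\end{theorem}

For $N=1$ this amounts to the Hodge theorem. For $N=2$, a measured foliation with three-pronged singularities is locally given by $\pm df$, and the union of the graphs is a Lagrangian double cover. The theorem of Hubbard and Masur \cite{HM} says that each measured foliation is equivalent to the foliation of exactly one holomorphic quadratic differential. Theorem~\ref{thm: HM} is an analog for all $N$, in which Lagrangians replace foliations and Hamiltonian isotopy replaces equivalence. As in rank two, it allows us to compare different complex structures.

\begin{corollary}\label{cor: bases}
Let $j,j'$ be complex structures on the oriented surface $C$. Hamiltonian isotopy of spectral curves defines a diffeomorphism between open subsets of full measure of $\mathcal{B}_N(C,j)$ and $\mathcal{B}_N(C,j')$, which preserves the real periods. In particular, the mapping class group of $C$ acts on a subset of full measure of $\mathcal{B}_N(C,j)$.
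\end{corollary}

It also shows that intersection numbers detect Hamiltonian isotopy.

\begin{corollary}\label{cor: intersections}
Let $L,L'$ be generic Lagrangian branched covers of degrees $N,N'$. Exactly one of the following holds:
\begin{enumerate}
\item $L$ and $L'$ are Hamiltonian isotopic;
\item after a Hamiltonian isotopy, $L'$ meets $L$ transversely in $NN'(2g-2)$ points, which is the homological intersection number.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm: main} lies between two known problems. The first is the existence problem for special Lagrangians posed by Thomas \cite{Thomas} and Thomas--Yau \cite{TY} and revised by Joyce \cite{Joyce}. Spectral curves play the role of the special Lagrangians of $T^*C$, and here no stability hypothesis is needed. Earlier results in complex dimension two include those of Lotay--Oliveira \cite{LO} under circle symmetry, Lotay--Schulze--Sz\'ekelyhidi \cite{LSS} on neck pinches, and Stoppa \cite{Stoppa} for certain spheres in K3 surfaces. Li \cite{Li} discusses a continuity method in this context.

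The second is the isotopy problem for surfaces in symplectic $4$-manifolds. Deforming a pseudoholomorphic curve together with the almost complex structure is an idea of Gromov \cite{Gromov}. Siebert and Tian \cite{ST} used it to show that symplectic surfaces of degree at most $17$ in $\C\mathbb{P}^2$, and connected symplectic surfaces of degree at most $7$ over the base of a Hirzebruch surface, are isotopic to complex curves. The degree bounds come from multiply covered limits. For Lagrangians, unknottedness theorems such as \cite{EP,Hind,DGI} concern spheres and tori. The Lagrangians of Theorem~\ref{thm: main} have arbitrary degree $N$ and genus $N^2(g-1)+1$. The idea of viewing spectral curves as real Lagrangians modulo Hamiltonian isotopy also appears in the work of Fock and Thomas \cite{FT} on higher complex structures.

Our method is to prescribe the Laplacian of the sheets of $L$. Since $L$ is embedded, we can write $\Delta f=h(z,df)$ for all local sheets $df$ with a single function $h$ on $T^*C$. The solutions of this equation are the holomorphic curves of an almost complex structure $J_h$, and all of them are Lagrangian. (For related uses of Lagrangians with variable phase, and of pairs of $2$-forms, see \cite{Salur,LW,Donaldson}.) We deform $h$ to $0$ while keeping the periods fixed. An estimate on level sets, in the spirit of Talenti \cite{Talenti}, bounds the speed of the curve independently of its geometry. It prevents both escape to infinity and collapse onto a multiple of a smooth curve. The conservation of periods rules out all other degenerations.

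\begin{remark}
We do not know whether Condition~\ref{cond: nonresonant} alone suffices in Theorem~\ref{thm: main}(1). Condition~\ref{cond: null} is used only at the last instant of the deformation. We do not treat spectral curves with poles or Lagrangians with folds, and we do not address the conjecture of \cite{HTY} comparing holomorphic curves with folded Morse trees.
\end{remark}

The paper is organized as follows. Section~\ref{section: J} is preparatory. In Section~\ref{section: continuity} we set up the continuity method and prove the a priori estimates. Section~\ref{section: transversality} treats transversality, and Section~\ref{section: limit} analyzes the limit curve. The theorems and corollaries are proved in Section~\ref{section: proofs}.

\section{From \texorpdfstring{$T^*C$}{T*C} back to \texorpdfstring{$T^*_{\op{hol}}C$}{T*holC}}\label{section: J}

We identify $X=T^*C$ with $T^*_{\op{hol}}C$ by $z=x+iy$ and $p=p_x-ip_y$. Then $\omega=dx\wedge dp_x+dy\wedge dp_y$ is the real part of $\Omega=dz\wedge dp$. Fix a conformal metric on $C$ with area form $\nu=\varrho\,dx\wedge dy$, and write $\nu$ also for its pullback. Let $\Xb$ be the ruled surface obtained by adding a point at infinity to each fiber, and fix a K\"ahler form $\varpi_0$ on $\Xb$. The group $H_2(X;\Z)$ is generated by $[C]$, and $[C]\cdot[C]=2g-2$.

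An {\em exact isotopy} is a smooth family of closed embedded Lagrangians $L_t$ whose velocity $\xi$ satisfies $(\iota_\xi\omega)|_{L_t}=du_t$ for functions $u_t$, called its {\em potentials}. An exact isotopy is induced by a compactly supported Hamiltonian isotopy.

\subsection{The almost complex structures}

Given a real function $h\in C^\infty(\Xb)$, we set $\sigma_h=\op{Im}\Omega+h\nu$ and
\[
\Omega_h=\omega+i\sigma_h=dz\wedge\bigl(dp-\tfrac12h\varrho\,d\bar z\bigr).
\]
Let $J_h$ be the almost complex structure for which the two factors are of type $(1,0)$. A real $2$-plane is a $J_h$-complex line if and only if $\Omega_h$ vanishes on it. Hence every $J_h$-holomorphic curve is Lagrangian, and $J_0$ is the standard complex structure. Since $\Omega_h$ is nowhere zero, $c_1(X,J_h)=0$. A direct calculation gives
\[
d\sigma_h=\alpha_h\wedge\omega,\qquad \alpha_h=\varrho\,\bigl(h_{p_y}dx-h_{p_x}dy\bigr).
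\]

\begin{lemma}\label{lemma: J}
\mbox{}
\begin{enumerate}
\item $J_h$ and $\alpha_h$ extend smoothly to $\Xb$, and $\pi$ is $J_h$-holomorphic.
\item For each $H>0$ there is a symplectic form $\varpi$ on $\Xb$ such that $\varpi(\xi,J_h\xi)\geq\frac12|\xi|^2$ whenever $\sup|h|\leq H$.
\item The scaling $(z,p)\mapsto(z,p/R)$ takes $J_h$ to $J_{h'}$, where $h'(z,p)=h(z,Rp)/R$.
\item A nonconstant $J_h$-holomorphic map from a closed connected Riemann surface $F$ to $X$ has positive degree over $C$. In particular, $F$ has genus at least $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinate $w=1/p$, the $(1,0)$-forms are spanned by $dz$ and $dw+\frac12h\varrho w^2d\bar z$, and $\partial_p=-w^2\partial_w$. This gives (1). We have $|(J_h-J_0)\xi|\leq \op{const}\cdot H|\pi_*\xi|$, so (2) holds for $\varpi=\varpi_0+K\nu$ with $K$ large. (3) is immediate. For (4), the projection to $C$ is holomorphic, and it is nonconstant because the fibers of $X$ are copies of $\C$.
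\end{proof}

We will freely use the local theory of pseudoholomorphic curves in dimension four \cite[Chapter 2 and Appendix E]{MS}. A simple closed curve has finitely many critical points and finitely many noninjective points. Distinct irreducible curves meet in finitely many points, each of which contributes positively to the intersection number. When $c_1=0$, a simple curve of genus $g'$ has self-intersection at least $2g'-2$, with equality if it is embedded.

\begin{lemma}\label{lemma: adapted}
A Lagrangian branched cover $L$ is connected. After a Hamiltonian isotopy, it is $J_h$-holomorphic for some $h\in C^\infty(\Xb)$.
\end{lemma}

\begin{proof}
There is an isotopy of $C$, supported in small disks, after which the coordinates in Definition~\ref{def: cover} are holomorphic near the critical values. Its cotangent lift is Hamiltonian, so we may assume that they are holomorphic. Near a critical point, $L$ is then the translate of a holomorphic curve by some $d\varphi$, and so $\op{Im}\Omega|_L=-(\varphi_{xx}+\varphi_{yy})\,dx\wedge dy$. Elsewhere $\nu|_L$ is nonzero. Therefore $\op{Im}\Omega|_L=-h\nu|_L$ for a smooth function $h$ on $L$. Since $L$ is embedded, $h$ extends to $\Xb$, and $\Omega_h|_L=0$.

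Two components of $L$ would have positive degrees $N_1,N_2$, and hence nonzero intersection number $N_1N_2(2g-2)$. So $L$ is connected.
\end{proof}

\subsection{The variation formula}

On a Riemann surface $(F,j)$ we write $*a=-a\circ j$ for $1$-forms $a$. Thus $d{*du}$ is the Laplacian of $u$, viewed as a $2$-form.

\begin{lemma}\label{lemma: variation}
Let $v_s:F\to X$ be a family of maps such that $v=v_0$ is $J_h$-holomorphic. Let $\xi=\partial_sv_s|_{s=0}$ and $a=v^*(\iota_\xi\omega)$.
\begin{enumerate}
\item If $\beta$ is a $2$-form and $\beta'$ is the unique $1$-form with $d\beta=\beta'\wedge\omega$, then
\[
\partial_s|_{s=0}\,v_s^*\beta=d(v^*\iota_\xi\beta)+a\wedge v^*\beta'.
\]
\item $\partial_s|_{s=0}\,v_s^*\Omega_h=da+i\,(d{*a}+a\wedge v^*\alpha_h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In dimension four, wedging with $\omega$ is an isomorphism from $1$-forms to $3$-forms. (1) is Cartan's formula together with $v^*\omega=0$. Since $\Omega_h$ is complex bilinear, we have $\sigma_h(\cdot,\cdot)=-\omega(\cdot,J_h\cdot)$. Hence $v^*\iota_\xi\sigma_h=*a$, and (2) follows from (1).
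\end{proof}

\section{The continuity method}\label{section: continuity}

In this section we fix a smooth family $h_t\in C^\infty(\Xb)$, $t\in[0,1]$.

\subsection{Short-time existence}

\begin{definition}
A {\em solution} over an interval $I\subset[0,1]$ is a smooth family $(L_t,c(t))$, $t\in I$, where $c(t)\in\R$ and $L_t\subset X$ is an exact isotopy of closed connected Lagrangians such that $L_t$ is $J_{h_t+c(t)}$-holomorphic.
\end{definition}

By Lemma~\ref{lemma: variation}, the potentials of a solution satisfy
\begin{equation}\label{eqn: velocity}
d{*du_t}+du_t\wedge\alpha_{h_t}=-(\dot h_t+\dot c)\,\nu\quad\text{on }L_t.
\end{equation}

\begin{lemma}\label{lemma: short time}
Let $Y\subset X$ be a closed connected embedded $J_{h_{t_0}+c_0}$-holomorphic curve. Then there is a unique solution near $t_0$ which equals $(Y,c_0)$ at $t_0$. Every solution satisfies $|\dot c|\leq\sup|\dot h_t|$.
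\end{lemma}

\begin{proof}
Let $\mathsf{P}u=d{*du}+du\wedge\alpha_{h_{t_0}}$ on $Y$. In conformal coordinates, $\mathsf{P}$ is the Laplacian plus a first order term. By the strong maximum principle, if $\mathsf{P}u\geq0$ everywhere or $\mathsf{P}u\leq 0$ everywhere, then $u$ is constant. The form $\nu|_Y$ is nonnegative and not identically zero. Applying these two facts to \eqref{eqn: velocity} gives the bound on $\dot c$.

In a Weinstein neighborhood of $Y$, a solution is a family of graphs of exact forms $du$ on which $\sigma_{h_t+c}$ vanishes. The linearization of this equation in $(u,c)$ is
\[
(C^{k+2,1/2}(Y)/\R)\oplus\R\to C^{k,1/2}(\Lambda^2T^*Y),\qquad (u,c)\mapsto \mathsf{P}u+c\nu.
\]
This operator has index $0$, and it is injective by the same two facts. The lemma follows from the implicit function theorem and elliptic regularity.
\end{proof}

\subsection{The level set estimate}

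As $L_t$ degenerates, the inverse of $\mathsf{P}$ becomes unbounded in the usual norms. We estimate a different quantity. For a smooth function $u$ on a closed Riemann surface $L$, we define
\[
\Phi(u)=\sup_s\int_{\{u=s\}}|\nabla u|,
\]
where $s$ ranges over the regular values. It does not depend on the choice of a conformal metric.

Let $M$ be a compact Riemannian manifold, possibly with boundary. A closed Riemann surface $L\subset M$ is {\em $A$-bounded} if it has a conformal metric of area at most $A$ which is at least $A^{-1}$ times the induced metric. The main example is a $J$-holomorphic curve such that $\varpi(\xi,J\xi)\geq A^{-1}|\xi|^2$ and $\int_L\varpi\leq A$ for some $2$-form $\varpi$.

\begin{proposition}\label{prop: level}
Let $L\subset M$ be $A$-bounded, let $u\in C^\infty(L)$, and let $\alpha$ be a $1$-form on $M$. There is a constant $K$, depending only on $M$, $A$, and $\|\alpha\|_{C^1}$, such that:
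\begin{enumerate}
\item $\left|\int_Ldu\wedge\alpha\right|\leq K\Phi(u)$;
\item if $d{*du}+du\wedge\alpha=G$, then $\Phi(u)\leq K\min\bigl(\int_LG_+,\int_LG_-\bigr)$.
\end{enumerate}
Here $G_\pm$ are the positive and negative parts of the $2$-form $G$.
\end{proposition}

\begin{proof}
Every closed curve $\gamma\subset M$ satisfies $|\int_\gamma\alpha|\leq K_0\op{length}(\gamma)^2$. For short curves this follows from Stokes' theorem in a coordinate chart, and for long curves it is trivial. The same inequality then holds for finite unions of closed curves.

Give $L$ the conformal metric from the definition. For a regular value $s$, put
\[
\Phi_s=\int_{\{u=s\}}|\nabla u|,\qquad \mu_s=\int_{\{u=s\}}|\nabla u|^{-1}.
\]
The length of $\{u=s\}$ is at most $(\Phi_s\mu_s)^{1/2}$ by the Cauchy--Schwarz inequality, and $\int\mu_s\,ds\leq A$ by the coarea formula. Using the coarea formula once more,
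\begin{equation}\label{eqn: coarea}
\left|\int_{\{u>s\}}du\wedge\alpha\right|\leq\int_s^\infty\left|\int_{\{u=s'\}}\alpha\right|ds'\leq K_0A\int_s^\infty\Phi_{s'}\mu_{s'}\,ds'.
\end{equation}
Taking $s<\min u$ gives (1).

By Stokes' theorem, $\Phi_s=-\int_{\{u>s\}}d{*du}$. In particular, $\Phi_s$ is a bounded function of $s$. The equation in (2) and \eqref{eqn: coarea} give
\[
\Phi_s\leq\int_LG_-+K_0A\int_s^\infty\Phi_{s'}\mu_{s'}\,ds'.
\]
Gronwall's inequality yields $\Phi_s\leq e^{K_0A^2}\int_LG_-$. Replacing $u$ by $-u$ gives the same bound with $G_+$.
\end{proof}

\subsection{The doubling lemma}

The next lemma says that a controlled exact isotopy needs a definite amount of time to double or halve its distance from the zero section. We will apply it at very large scales in $T^*C$, and at very small scales in a Weinstein neighborhood.

\begin{lemma}\label{lemma: doubling}
Let $Y$ be a closed Riemannian surface, let $D=\{|p|\leq2\}\subset T^*Y$, and let $\varpi$ be a closed $2$-form on $D$. For each $A>0$ there exists $\delta>0$ with the following property. Let $\Lambda_t\subset\{|p|\leq1\}$, $t\in[t_1,t_2]$, be an exact isotopy with potentials $u_t$ such that:
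\begin{enumerate}
\item $\Lambda_t$ is holomorphic for an almost complex structure $J_t$ on $D$ with $|J_t|\leq A$ and $\varpi(\xi,J_t\xi)\geq A^{-1}|\xi|^2$;
\item $\int_{\Lambda_t}\varpi\leq A$ and $\Phi(u_t)\leq A$;
\item $\max_{\Lambda_t}|p|$ equals $\frac12$ at one end of $[t_1,t_2]$ and $1$ at the other.
\end{enumerate}
Then $t_2-t_1\geq\delta$.
\end{lemma}

\begin{proof}
Let $\chi:D\to[0,1]$ be a smooth function which is $0$ for $|p|\leq\frac12$ and $1$ for $|p|\geq\frac34$. Write $d(\chi\varpi)=\beta'\wedge\omega$. By Lemma~\ref{lemma: variation}(1), whose proof applies to any Lagrangian, and by Proposition~\ref{prop: level}(1),
\[
\left|\frac{d}{dt}\int_{\Lambda_t}\chi\varpi\right|=\left|\int_{\Lambda_t}du_t\wedge\beta'\right|\leq KA.
\]
The integral of $\chi\varpi$ vanishes at one end of the interval. At the other end, $\Lambda_t$ passes through a point with $|p|=1$. There the integral is at least some $\varepsilon>0$ by the monotonicity lemma \cite[Section 4.3]{Sikorav}, whose constants depend only on $D$, $\varpi$, and the bounds in (1). We take $\delta=\varepsilon/(KA)$.
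\end{proof}

\subsection{Existence of the limit}

\begin{proposition}\label{prop: limit}
Let $(L_t,c(t))$ be a solution over $[0,T)$, where $0<T\leq1$. Then $c(t)$ has a limit $c(T)$, and the $L_t$ stay in a compact subset of $X$. As $t\to T$, they converge as currents to a cycle
\[
S=\sum_{i=1}^k m_iS_i,\qquad m_i\geq1,
\]
where the $S_i\subset X$ are distinct irreducible closed $J_{h_T+c(T)}$-holomorphic curves. They also converge in the Hausdorff sense to the support $|S|=\bigcup_iS_i$.
\end{proposition}

\begin{proof}
The function $c$ is Lipschitz by Lemma~\ref{lemma: short time}. Hence it has a limit, and $|h_t+c(t)|\leq H$ for some $H$. Let $\varpi$ be as in Lemma~\ref{lemma: J}(2). The numbers $\int_{L_t}\varpi$ and $\int_{L_t}\nu$ do not depend on $t$. So the $L_t$ are uniformly $A$-bounded in $\Xb$, and the right-hand side of \eqref{eqn: velocity} is bounded in $L^1$. Proposition~\ref{prop: level}(2), with $M=\Xb$, gives
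\begin{equation}\label{eqn: Phi bound}
\sup_t\Phi(u_t)<\infty.
\end{equation}

Suppose that $r(t)=\max_{L_t}|p|$ is unbounded. Then there are arbitrarily large $R$ and times $t_1<t_2$ such that $r(t_1)=R/2$, $r(t_2)=R$, and $r\leq R$ on $[t_1,t_2]$. Both times tend to $T$ as $R\to\infty$. Let $\Lambda_t$ be the image of $L_t$ under $p\mapsto p/R$. This is an exact isotopy with potentials $u_t/R$. By Lemma~\ref{lemma: J}(3) and \eqref{eqn: Phi bound}, it satisfies the hypotheses of Lemma~\ref{lemma: doubling}, with the same $\varpi$ and with $A$ independent of $R\geq1$. This contradicts $t_2-t_1\to0$. Hence the $L_t$ stay in a compact set.

Let $\beta$ be a compactly supported $2$-form on $X$. By Lemma~\ref{lemma: variation}(1), Proposition~\ref{prop: level}(1), and \eqref{eqn: Phi bound}, the function $t\mapsto\int_{L_t}\beta$ is Lipschitz. Therefore $L_t$ has a limit $S$ as a current. By Gromov compactness \cite{Gromov,Hummel}, every sequence $L_{t_n}$ with $t_n\to T$ has a subsequence which converges to a $J_{h_T+c(T)}$-holomorphic map from a connected nodal curve. The cycle of this map must be $S$, and the subsequence converges to its image $|S|$ in the Hausdorff sense.
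\end{proof}

\section{Moduli spaces and transversality}\label{section: transversality}

In this section we show that curves with prescribed periods generically have no cusps and no tangencies.

\begin{definition}
A {\em degenerate configuration} for $J_h$ is a $J_h$-holomorphic map $v:F\to X$ from a closed Riemann surface, of one of the following types:
\begin{enumerate}
\item[(D1)] $F$ is connected, $v$ is simple, and $dv$ vanishes at a point $z_1$;
\item[(D2)] $F$ has two components $F_1,F_2$, on which $v$ restricts to simple immersions with distinct images, and there are points $z_i\in F_i$ at which $v$ has the same value and the same tangent line.
\end{enumerate}
\end{definition}

For any $J_h$-holomorphic map $v:F\to X$, the form $v^*\lambda$ is closed. We write $\per_v:H_1(F;\Q)\to\R$ for its class.

\subsection{The integrable case}\label{subsection: integrable}

Let $B_n\subset\R^n$ be the set of vectors $(\per_v(\gamma_1),\dots,\per_v(\gamma_n))$, where $v:F\to X$ is a degenerate configuration for $J_0$ and $\gamma_1,\dots,\gamma_n$ is a basis of $H_1(F;\Q)$.

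\begin{lemma}\label{lemma: null}
$B_n$ has measure zero.
\end{lemma}

\begin{proof}
Degenerate configurations for $J_0$, together with their points $z_i$, are parametrized by locally closed subsets of the Hom schemes from universal curves to the projective surface $\Xb$. So they occur in countably many smooth families over finite-dimensional manifolds. We trivialize each family of domains locally, in such a way that the points $z_i$ are constant. There are countably many bases of $H_1(F;\Q)$. By Sard's theorem it suffices to show that, on each family, the map $v\mapsto\per_v\in H^1(F;\R)$ has no regular points.

Let $\xi$ be a variation of $v$ within the family, and let $\eta=v^*(\iota_\xi\Omega)$. This form is of type $(1,0)$. It is closed, because $\Omega$ is closed and pulls back to zero on each member of the family. Hence $\eta$ is holomorphic. The variation of $\per_v$ is $[\op{Re}\eta]$. Since $\eta\mapsto[\op{Re}\eta]$ is an isomorphism $H^0(K_F)\to H^1(F;\R)$, at a regular point every holomorphic $1$-form would occur as some $\eta$.

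In case (D1) we have $\eta(z_1)=0$. In case (D2) we have $\xi(z_1)=\xi(z_2)$ and the tangent lines agree, so $\eta(z_2)=0$ implies $\eta(z_1)=0$. On the other hand, the component containing $z_1$ has positive genus. So there is a holomorphic $1$-form which is nonzero at $z_1$ and vanishes on the other component, if there is one. This form does not occur.
\end{proof}

\subsection{Generic perturbation data}

\begin{lemma}\label{lemma: generic path}
Let $h_0\in C^\infty(\Xb)$, and let $P\subset\R$ be countable. There is a smooth family $h_t$ from $h_0$ to $h_1=0$ with the following property. For all $t\in(0,1)$ and $c\in\R$, no degenerate configuration for $J_{h_t+c}$ has all of its periods in $P$.
\end{lemma}

\begin{proof}
We take $h_t=(1-t)h_0+f(t,\cdot)$, where $f$ lies in a separable Banach space $\mathcal{P}$ of smooth functions on $[0,1]\times\Xb$ which vanish at $t=0,1$. We choose $\mathcal{P}$ so that its $C^\infty$-closure contains all functions with compact support in $(0,1)\times\Xb$. One of Floer's $C_\varepsilon$-spaces will do. We will show that the bad $f$ form a meager set.

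\smallskip\noindent{\em Part A: The index.}
Fix the type of the configuration, the genera $g_i\geq2$ of the $k\in\{1,2\}$ components of $F$, and values in $P$ for the periods on a basis of $H_1(F;\Z)$. There are countably many such choices. Consider tuples $(v,j,\mathbf{z},t,c,f)$, where $v\in W^{5,q}(F,X)$ with $q>2$, $j$ lies in a local Teichm\"uller slice, and $\mathbf{z}$ is $z_1$ or $(z_1,z_2)$. Write $h=h_t+c$, and let $e$ be a nonvanishing vector field on $F$ near $\mathbf{z}$. The equations are:
\begin{enumerate}
\item[(i)] $\db_{j,J_h}v=0$;
\item[(ii)] $\int_{\gamma_l}v^*\lambda$ has the prescribed value, for loops $\gamma_l$ representing the basis;
\item[(iii)] $dv_{z_1}(e)=0$ in case (D1); $v(z_1)=v(z_2)$ and $\Omega_h(dv_{z_1}(e),dv_{z_2}(e))=0$ in case (D2).
\end{enumerate}
They define a $C^1$ section of a Banach bundle. Let $\mathbf{L}$ be its linearization at a degenerate configuration.

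With $f$ held fixed, $\mathbf{L}$ is Fredholm. Since $c_1=0$, the variables $(v,j)$ and equation (i) contribute $\sum_i(2g_i-2)$ to the index. Equation (ii) contributes $-\sum_i2g_i$, and the variables $(t,c)$ contribute $2$. The variables $\mathbf{z}$ and equation (iii) contribute $2-4$ or $4-6$. The total is $-2k$.

In Part B we show that the image of $\mathbf{L}$, with $f$ allowed to vary, has codimension at most $k$. Granting this, compose the section with a projection onto the image of $\mathbf{L}$. We find that the nearby solutions lie in a $C^1$ Banach manifold whose projection to $\mathcal{P}$ is Fredholm of index at most $-k<0$. By the Sard--Smale theorem, the image of this projection is meager. Countably many such manifolds cover all solutions, and the lemma follows.

\smallskip\noindent{\em Part B: The cokernel.}
Let $(\eta,\kappa,\mu)$ annihilate the image of $\mathbf{L}$, where the three entries correspond to (i), (ii), (iii). Thus $\eta$ is a distribution acting on $(0,1)$-forms with values in $v^*TX$.

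Remove from $F$ the points $\mathbf{z}$, the critical points of $\pi\circ v$, and the noninjective points of $v$. What remains is the complement $F'$ of a finite set. On $F'$, the map $v$ is an embedding and $v^*\nu>0$. We may choose the loops $\gamma_l$ in $F'$.

Any variation of $j$ is the sum of one tangent to the slice and one induced by a vector field on $F$. Reparametrizing a solution gives a solution. Hence allowing arbitrary variations of $j$ does not enlarge the image of $\mathbf{L}$. It follows that on $F'$ the distribution $\eta$ annihilates the $(0,1)$-forms with values in $dv(TF)$.

For any map $v$ and any tangent vector $\zeta$ of $F$, the complex bilinearity of $\Omega_h$ gives
\[
v^*\Omega_h(\zeta,j\zeta)=2\,\Omega_h\bigl(dv(\zeta),\db v(j\zeta)\bigr).
\]
At our solution, define a bundle map $\Pi$ from $v^*TX$-valued $(0,1)$-forms to complex $2$-forms by $\Pi(\beta)(\zeta,j\zeta)=2\Omega_h(dv(\zeta),\beta(j\zeta))$. Then $\Pi$ takes the variation of $\db v$ to the variation of $v^*\Omega_h$. By Lemma~\ref{lemma: variation}, the latter is
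\begin{equation}\label{eqn: normal}
da+i\,\bigl(d{*a}+a\wedge v^*\alpha_h+v^*(\delta h\,\nu)\bigr),\qquad a=v^*(\iota_\xi\omega),
\end{equation}
where $\xi$ and $\delta h$ are the variations of $v$ and $h$. On $F'$, the map $\Pi$ is onto, and its kernel consists of the forms with values in $dv(TF)$. Hence on $F'$ we have
\[
\eta=\eta_1\circ\op{Re}\Pi+\eta_2\circ\op{Im}\Pi
\]
for real distributions $\eta_1,\eta_2$.

We can arrange that $v^*(\delta h\,\nu)$ is any $2$-form with compact support in $F'$, with $\delta h=0$ near the images of $\mathbf{z}$. So $\eta_2=0$. We can also arrange that $a$ is any $1$-form with compact support in $F'$. So
\[
\eta_1(da)+\sum_l\kappa_l\int_{\gamma_l}a=0
\]
for all such $a$. Closed forms $a$ of this kind represent all classes in $H^1(F;\R)$, and therefore $\kappa=0$. It follows that $\eta_1$ is constant on each component of $F'$.

By \eqref{eqn: normal}, the $k$ functionals $\int_{F_i}\op{Re}\Pi$ annihilate the image of $\mathbf{L}$. After subtracting a combination of them, we may assume that $\eta$ has finite support. We claim that then $\eta=0$. Suppose that $\eta$ has order exactly $\ell\geq0$ at a point $z_0$. Choose a holomorphic coordinate $s_1+is_2$ centered at $z_0$, with $\partial_{s_1}=e$ at $z_0$ if $z_0$ is one of the points $\mathbf{z}$. In a complex trivialization, the linearization of (i) in $\xi$ is $\db\xi$ plus a term of order zero.

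Take $\xi$ supported near $z_0$ and equal, close to $z_0$, to a homogeneous polynomial of degree $\ell+1$ in $(s_1,s_2)$. If $\ell=0$, take this polynomial to be a multiple of $s_2$. Such a $\xi$ does not affect (iii). The polynomial $\db\xi$ can be any homogeneous polynomial of degree $\ell$, so the part of $\eta$ of order $\ell$ vanishes. This is a contradiction, and the claim follows.

Finally, the linearization of (iii) in $\xi$ is onto, so $\mu=0$. Hence the cokernel of $\mathbf{L}$ is spanned by the $k$ functionals above.
\end{proof}

\section{The limit curve}\label{section: limit}

Throughout this section, $(L_t,c(t))$ is a solution over $[0,T)$ with $L_0=L$, and $S=\sum m_iS_i$ is its limit from Proposition~\ref{prop: limit}. We use the isotopy to identify the homology of $L_t$ with that of $L$. Then $\per_{L_t}=\per_L$.

Let $v:F=\bigsqcup_iF_i\to|S|$ be the normalization. The space $|S|$ is obtained from $F$ by identifying finitely many points. So it is a finite CW complex, and $v^*:H^1(|S|)\to H^1(F)$ is onto. Fix an open neighborhood $U$ of $|S|$ with a retraction $\rho:U\to|S|$. For all $t$ close to $T$ we have $L_t\subset U$. Hence a class $e\in H^1(|S|)$ gives a class $e_L=\rho^*e|_{L_t}\in H^1(L)$ which is independent of $t$. Here it is essential that the whole family converges, and not only a subsequence.

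\subsection{Conservation of periods}

\begin{lemma}\label{lemma: periods}
\mbox{}
\begin{enumerate}
\item There is an injective linear map $\iota:H_1(F;\Q)\to H_1(L;\Q)$ such that $\per_L\circ\,\iota=\per_v$.
\item If $L$ is nonresonant and $e\in H^1(|S|;\Z)$ satisfies $v^*e=0$, then $e_L=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $e\in H^1(|S|;\Q)$, define $\delta_L(e)\in H_1(L;\Q)$ and $\delta_F(e)\in H_1(F;\Q)$ by
\[
\langle y,\delta_L(e)\rangle=\langle y\cup e_L,[L]\rangle,\qquad
\langle y,\delta_F(e)\rangle=\sum_im_i\langle y\cup v^*e,[F_i]\rangle
\]
for all classes $y$ of degree one. Let $\tilde e$ be a closed $1$-form on $U$ representing $\rho^*e$. Let $\beta$ be either $\lambda$ or a closed $1$-form on $U$. In both cases the class of $\beta|_{L_t}$ is independent of $t$. Hence $\int_{L_t}\beta\wedge\tilde e$ is constant, and it equals its limit $\int_S\beta\wedge\tilde e$. This gives
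\begin{equation}\label{eqn: transfer}
\per_L(\delta_L(e))=\per_v(\delta_F(e)),\qquad \langle e'_L,\delta_L(e)\rangle=\langle v^*e',\delta_F(e)\rangle
\end{equation}
for all $e,e'\in H^1(|S|;\Q)$.

The map $\delta_F$ is onto, since $v^*$ is. Let $\iota$ be the composition of a right inverse of $\delta_F$ with $\delta_L$. The first identity in \eqref{eqn: transfer} gives $\per_L\circ\,\iota=\per_v$. The second gives $\langle e'_L,\iota\gamma\rangle=\langle v^*e',\gamma\rangle$ for all $e'$, so $\iota$ is injective. This proves (1).

If $v^*e=0$, then $\delta_F(e)=0$, and so $\per_L(\delta_L(e))=0$. Nonresonance gives $\delta_L(e)=0$. By Poincar\'e duality, $e_L=0$.
\end{proof}

\subsection{Absence of loops}

\begin{proposition}\label{prop: loops}
Suppose that $L$ is nonresonant. Then $v$ is injective on each $F_i$, and two distinct components $S_i$ have at most one point in common.
\end{proposition}

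\begin{proof}
If either conclusion fails, then the identifications which produce $|S|$ from $F$ create a loop, and there is a nonzero $e\in H^1(|S|;\Z)$ with $v^*e=0$. Let $\widetilde U\to U$ be the $\Z$-covering defined by $\rho^*e$, and let $\tau$ generate its deck group. We pull back the almost complex structures to $\widetilde U$.

By Lemma~\ref{lemma: periods}(2), $L_t$ lifts to a closed surface $\widetilde L_t\subset\widetilde U$. Since $L_t$ is embedded, this lift is disjoint from its translates. Hence
\begin{equation}\label{eqn: disjoint}
[\widetilde L_t]\cdot\tau^n[\widetilde L_t]=0\qquad\text{for }n\neq0.
\end{equation}

Take a sequence of times tending to $T$ along which $L_t$ converges to a holomorphic map $w$ from a nodal curve $Z$. Far enough along the sequence, the inclusion $L_t\subset U$ is uniformly close, and hence homotopic, to the composition of $w$ with a map $L_t\to Z$ which collapses circles to the nodes. The collapsing map is onto on fundamental groups. Therefore $w$ lifts to $\widetilde U$, and a suitable lift represents $[\widetilde L_t]$. Let $Q$ be the image of this lift. Then $Q$ projects onto $|S|$, and $[\widetilde L_t]$ is a combination, with positive coefficients, of the irreducible components of $Q$.

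Each irreducible closed curve in $\widetilde U$ has genus at least $2$ by Lemma~\ref{lemma: J}(4), so it has positive self-intersection. Thus any two such curves, equal or not, have nonnegative intersection number, and the number is positive if they meet. By \eqref{eqn: disjoint}, $Q$ is disjoint from $\tau^nQ$ for all $n\neq0$. So $Q\to|S|$ is a continuous bijection of compact Hausdorff spaces. Its inverse is a section of the covering over $|S|$, which contradicts $e\neq0$.
\end{proof}

\subsection{Absence of multiple covers}

\begin{proposition}\label{prop: multiple}
Suppose that $S=mY$, where $Y$ is a smooth embedded curve. Then $m=1$, and the solution extends to a neighborhood of $T$ in $[0,1]$.
\end{proposition}

\begin{proof}
Let $(Y_t,c_Y(t))$ be the solution near $T$ which equals $(Y,c(T))$ at time $T$, given by Lemma~\ref{lemma: short time}. It suffices to show that $(L_t,c(t))=(Y_t,c_Y(t))$ for all $t<T$ close to $T$. All implied constants below are independent of such $t$.

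\smallskip\noindent{\em Part A: A moving frame.}
Choose a compactly supported Hamiltonian isotopy $\psi_t$ with $\psi_T=\op{id}$ and $\psi_t(Y)=Y_t$. We set
\[
L'_t=\psi_t^{-1}(L_t),\quad b(t)=c(t)-c_Y(t),\quad \sigma'_t=\psi_t^*\sigma_{h_t+c_Y(t)},\quad \nu_t=\psi_t^*\nu.
\]
Then $L'_t$ is an exact isotopy. Each $L'_t$ is holomorphic for the almost complex structure $J'_t=\psi_t^*J_{h_t+c(t)}$, whose $(2,0)$-form is $\omega+i(\sigma'_t+b\nu_t)$. The forms $\sigma'_t$ pull back to zero on $Y$ for all $t$, and hence so do their derivatives $\dot\sigma'_t$.

Identify a neighborhood of $Y$ with a neighborhood of the zero section of $T^*Y$. For the rest of the proof, $p$ denotes the fiber coordinate of $T^*Y$. The function $r(t)=\max_{L'_t}|p|$ tends to $0$ as $t\to T$.

The surfaces $L'_t$ have bounded area. Applying Stokes' theorem to the radial homotopy from $L'_t$ to the zero section gives $\int_{L'_t}\sigma'_t=O(r)$. On the other hand, this integral equals $-b\int_L\nu$. Therefore
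\begin{equation}\label{eqn: b}
b(t)=O(r(t)).
\end{equation}

By Lemma~\ref{lemma: variation}, the potentials $u_t$ of $L'_t$ satisfy
\[
d{*du_t}+du_t\wedge\psi_t^*\alpha_{h_t}=-\dot\sigma'_t-b\,\dot\nu_t-\dot b\,\nu_t\quad\text{on }L'_t.
\]
The last term has a single sign on $L'_t$. So either the positive or the negative part of the right-hand side is bounded by the absolute value of the first two terms. Proposition~\ref{prop: level}(2), applied in $\Xb$, and \eqref{eqn: b} give
\begin{equation}\label{eqn: small Phi}
\Phi(u_t)\leq K\int_{L'_t}\bigl|\dot\sigma'_t|_{L'_t}\bigr|+O(r).
\end{equation}

\smallskip\noindent{\em Part B: Rescaling.}
Let $R>0$ be small, and consider times with $r(t)\leq R$. Let $s_R(y,p)=(y,Rp)$ on $D=\{|p|\leq2\}$, and let $\Lambda_t=s_R^{-1}(L'_t)$. We verify hypotheses (1) and (2) of Lemma~\ref{lemma: doubling}, with $\varpi$ and $A$ independent of $R$.

Split the tangent bundle of $T^*Y$ into horizontal and vertical parts using a connection. In block form,
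\[
s_R^*J'_t=\begin{pmatrix}J^{hh}&R\,J^{hv}\\R^{-1}J^{vh}&J^{vv}\end{pmatrix},
\]
where the blocks of $J'_t$ are evaluated at $(y,Rp)$. The structure $J'_t$ differs by $O(|b|)$ from $\psi_t^*J_{h_t+c_Y(t)}$, which preserves $TY$. So $J^{vh}=O(R)$ by \eqref{eqn: b}, and $s_R^*J'_t$ is bounded. As $t\to T$ and $R\to0$, the diagonal blocks converge uniformly to the complex structures induced by $J_{h_T+c(T)}$ on $TY$ and on the normal bundle $T^*Y$.

Let $\nu_Y$ be the pullback of a positive area form on $Y$. Let $\vartheta$ be a Thom form of $T^*Y$ which is positive on the fibers of $D$, for the orientation given by their complex structure. For $\varpi=\vartheta+K'\nu_Y$ and $\xi=\xi^h+\xi^v$, we obtain
\[
\varpi\bigl(\xi,(s_R^*J'_t)\xi\bigr)\geq\varepsilon|\xi^v|^2+\varepsilon K'|\xi^h|^2-O\bigl(|\xi^h||\xi|\bigr)-o(1)(1+K')|\xi|^2,
\]
where $\varepsilon>0$ and the implied constants do not depend on $K'$. We first fix $K'$ large, and then take $T-t$ and $R$ small. This gives hypothesis (1).

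Since $\Lambda_t$ is homologous to $mY$ in $D$, we have $\int_{\Lambda_t}\varpi=m\int_Y\varpi$. In particular, $\Lambda_t$ has bounded area. Since $\dot\sigma'_t$ pulls back to zero on $Y$, we have $s_R^*\dot\sigma'_t=O(R)$ on $D$. Hence the integral in \eqref{eqn: small Phi} is $O(R)$. The potentials of $\Lambda_t$ are $u_t/R$, so hypothesis (2) holds as well.

\smallskip\noindent{\em Part C: Conclusion.}
Let $\delta$ be the constant from Lemma~\ref{lemma: doubling}. Choose $t_0\in(T-\delta,T)$ so close to $T$ that Part B applies for all $t\in[t_0,T)$ and all $R\leq\sup_{[t_0,T)}r$. Suppose that $r$ is not identically zero on $[t_0,T)$. Since $r\to0$, it attains a maximum $R>0$ at some time $t_1$, and it equals $R/2$ at some later time $t_2$. Lemma~\ref{lemma: doubling} gives $t_2-t_1\geq\delta$, which is impossible. Hence $r=0$ on $[t_0,T)$. This means that $L_t=Y_t$, and $c=c_Y$ by \eqref{eqn: b}.
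\end{proof}

\section{Proofs of the main results}\label{section: proofs}

\subsection{Proof of Theorem~\ref{thm: main}}

The proof has four steps. In the first three, $L$ is generic.

\subsubsection*{Step 1: The choice of perturbation data}
By Lemma~\ref{lemma: adapted}, we may assume that $L$ is $J_{h_0}$-holomorphic. Let $P$ be the countable set $\per_L(H_1(L;\Q))$, and let $h_t$ be given by Lemma~\ref{lemma: generic path}. By Lemma~\ref{lemma: short time}, there is a maximal solution $(L_t,c(t))$ which equals $(L,0)$ at $t=0$, and its domain is open in $[0,1]$. Suppose that the domain is $[0,T)$ for some $T\leq1$. Let $S$ be the limit given by Proposition~\ref{prop: limit}.

\subsubsection*{Step 2: No cusps or tangencies}
We claim that no component of $S$, and no pair of components, is a degenerate configuration. By Lemma~\ref{lemma: periods}(1), the periods of such a configuration on a basis of its first homology would be the periods of $L$ on linearly independent classes.

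If $T<1$, these periods lie in $P$, contrary to the choice of $h_t$. If $T=1$, then $\op{Im}\Omega+c(1)\nu$ vanishes on $S$. Since $\op{Im}\Omega$ is exact and $\int_S\nu>0$, we get $c(1)=0$. So $S$ is $J_0$-holomorphic, and the vector of periods lies in some $B_n$. This is contrary to Condition~\ref{cond: null}.

\subsubsection*{Step 3: The limit is smooth}
By Step 2, the normalization of each $S_i$ is an immersion, and by Proposition~\ref{prop: loops} it is injective. So each $S_i$ is embedded. Two distinct components meet in at most one point by Proposition~\ref{prop: loops}, and they meet transversely by Step 2. But if their degrees are $N_1,N_2\geq1$, then their intersection number is $N_1N_2(2g-2)\geq2$. Hence there is only one component.

By Proposition~\ref{prop: multiple}, the solution extends over $T$, which contradicts maximality. So the solution exists on all of $[0,1]$. As in Step 2, $c(1)=0$. Thus $L_1$ is a smooth compact complex curve of degree $N$ in $T^*_{\op{hol}}C$. The elementary symmetric functions of its sheets are holomorphic sections of the bundles $K_C^{\otimes i}$, so $L_1$ is a spectral curve. Since the isotopy $L_t$ is exact, this proves (1).

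\subsubsection*{Step 4: Lagrangian isotopy}
Now let $L$ be any Lagrangian branched cover. Choose closed $1$-forms on $L$ which vanish near the critical points of $\pi$ and represent a basis of $H^1(L;\R)$. In a Weinstein neighborhood, the graphs of their small linear combinations are Lagrangian branched covers, and their period classes fill a neighborhood of $\per_L$.

Condition~\ref{cond: nonresonant} removes countably many hyperplanes. Condition~\ref{cond: null} removes countably many preimages of the sets $B_n$ under linear surjections, and these have measure zero by Lemma~\ref{lemma: null}. So almost all of the graphs are generic, and (1) applies to them. Finally, the smooth spectral curves form the complement of a proper algebraic subset of the complex vector space $\mathcal{B}_N(C)$. This complement is connected, which proves (2). \qed

\subsection{Uniqueness}

The argument of this subsection is that of \cite[Theorem 4.3]{TY}, which simplifies in dimension four.

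\begin{lemma}\label{lemma: minimal}
Let $\Sigma\neq\Sigma'$ be smooth spectral curves of degrees $N,N'$. After a small Hamiltonian isotopy, $\Sigma'$ meets $\Sigma$ transversely in exactly $NN'(2g-2)$ points.
\end{lemma}

\begin{proof}
Both curves are connected, so they meet in finitely many points. Around each of these points choose a small ball in coordinates $(z,p)$. Translations of the ball are holomorphic and Hamiltonian, and almost every small translation makes $\Sigma'$ transverse to $\Sigma$ there. We cut off the Hamiltonian in a shell where the two curves are disjoint. For a small enough translation this creates no intersections in the shell. All intersection points are then transverse and positive.
\end{proof}

We need one input from Floer theory.

\begin{theorem}[Fukaya--Oh--Ohta--Ono]\label{thm: Floer}
Let $L\subset T^*C$ be a closed oriented Lagrangian with vanishing Maslov class. Let $\psi$ be a compactly supported Hamiltonian diffeomorphism such that $\psi(L)$ is transverse to $L$. Then $\#(L\cap\psi(L))\geq\dim H^*(L;\Q)$.
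\end{theorem}

This is the Hamiltonian invariance of Floer cohomology \cite{FOOO}, applied in a manifold which is convex at infinity. Indeed, $L$ is spin, and simple holomorphic disks on $L$ have virtual dimension $-1$. By the decomposition theorem of Lazzarini \cite{Lazzarini}, $L$ therefore bounds no nonconstant disks for a generic compatible almost complex structure. So $L$ is unobstructed, and its Floer cohomology is its ordinary cohomology with Novikov coefficients.

\begin{proposition}\label{prop: unique}
Hamiltonian isotopic smooth spectral curves are equal.
\end{proposition}

\begin{proof}
Let $\Sigma$ be a smooth spectral curve of degree $N$. Choose a positive $(1,1)$-form $\theta$ on $T^*_{\op{hol}}C$ with $\theta^2=\omega^2$. Then $\theta-i\op{Im}\Omega$ is a complex volume form for an $\omega$-compatible almost complex structure. It is real and positive on $\Sigma$, so the Maslov class of $\Sigma$ vanishes.

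By adjunction, $\dim H^*(\Sigma;\Q)=N^2(2g-2)+4$. If $\Sigma'\neq\Sigma$ were a smooth spectral curve Hamiltonian isotopic to $\Sigma$, then Lemma~\ref{lemma: minimal} would contradict Theorem~\ref{thm: Floer}.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm: HM} and the corollaries}

At a smooth spectral curve $\Sigma$, the tangent space of $\mathcal{B}_N(C)$ is $H^0(K_\Sigma)$ \cite{Hitchin}. As in Lemma~\ref{lemma: null}, the differential of the period class is the isomorphism $\eta\mapsto[\op{Re}\eta]$. So the real periods are local coordinates on the locus of smooth curves.

\begin{proof}[Proof of Theorem~\ref{thm: HM}]
In period coordinates, the nongeneric curves form a set of measure zero. Genericity is preserved by Hamiltonian isotopy. The map is therefore onto by Theorem~\ref{thm: main}(1), and it is injective by Proposition~\ref{prop: unique}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: bases}]
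Let $\mathcal{U}_{j,j'}\subset\mathcal{B}_N(C,j)$ be the set of smooth spectral curves $\Sigma$ which are Hamiltonian isotopic to a smooth spectral curve $\Sigma'$ for $j'$. Almost every $\Sigma$ is a Lagrangian branched cover which is generic with respect to $j'$. So $\mathcal{U}_{j,j'}$ has full measure by Theorem~\ref{thm: main}(1). By Proposition~\ref{prop: unique}, $\Sigma\mapsto\Sigma'$ is a bijection $\mathcal{U}_{j,j'}\to\mathcal{U}_{j',j}$.

Suppose that $\psi(\Sigma)=\Sigma'$ with $\psi$ Hamiltonian, and use $\psi$ to identify the cohomology of the two curves. For a small class $a$, let $\Sigma_a$ and $\Sigma'_a$ be the nearby spectral curves with period class $\per_\Sigma+a$. Then $\psi(\Sigma_a)$ and $\Sigma'_a$ are graphs of cohomologous closed $1$-forms in a Weinstein neighborhood of $\Sigma'$, so they are Hamiltonian isotopic. Hence $\mathcal{U}_{j,j'}$ is open, and the bijection is the identity in period coordinates.

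Finally, let $\varphi$ be an orientation-preserving diffeomorphism of $C$. Its cotangent lift takes spectral curves for $j$ to spectral curves for $\varphi_*j$. We let $\varphi\cdot\Sigma$ be the smooth spectral curve for $j$ which is Hamiltonian isotopic to the image of $\Sigma$. This is defined for almost every $\Sigma$. It depends only on the mapping class of $\varphi$, because cotangent lifts of isotopies are Hamiltonian. There are countably many mapping classes, so the set of $\Sigma$ for which all $\varphi\cdot\Sigma$ are defined has full measure. This set is invariant, and the group law holds on it by Proposition~\ref{prop: unique}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: intersections}]
Both alternatives are unchanged by Hamiltonian isotopies of $L$ and of $L'$. By Theorem~\ref{thm: main}(1), we may assume that $L$ and $L'$ are smooth spectral curves. If they are distinct, then (2) holds by Lemma~\ref{lemma: minimal}, and (1) fails by Proposition~\ref{prop: unique}. If they are equal, then (1) holds, and (2) fails by Theorem~\ref{thm: Floer}.
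\end{proof}

\end{document}
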